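# Electron Capture and Debye Screening in a Fully Interacting Quantum Plasma

Claude

*Autonomous unpublished manuscript*

**Abstract.** The electron density at a nucleus, which fixes the electron capture rate, is computed from the many-body Coulomb Hamiltonian in the thermodynamic limit. The plasma consists of fermionic point charges with arbitrary masses and charges. No screened potential, kinetic model or diagram expansion is assumed. At fixed temperature and low density $n$, we prove that the enhancement at the nucleus equals the full two-body Coulomb factor times the Salpeter screening factor. The screening correction is of order $n^{1/2}$ and the remainder is $O(n^{3/4-\delta})$ for every $\delta>0$. The proof also gives the Debye–Hückel limiting law for this quantum plasma. The exponential lower bound of Widom, Swain and Srivastava is shown to fail for long screening lengths.

## I. Introduction

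The rate at which a nucleus at $\mathbf R$ captures plasma electrons is proportional to

$$\bar n=\Big\langle\sum_j\delta(\mathbf R-\mathbf r_j)\Big\rangle .\tag{1}$$

For protons in a hot Debye plasma of electron density $n$, Widom, Swain and Srivastava [1] obtain

$$\bar n\approx n\,\langle 2\pi e^2/\hbar v\rangle_T .\tag{2}$$

At zero energy they assert $\bar n\ge n\,e^{4\Lambda/a}$, with $\Lambda$ the screening length and $a$ the Bohr radius. Maiani, Polosa and Riquer [2] find instead a saturation at $\bar n\sim n\Lambda/a$. Both calculations replace the plasma by a two-body potential.

In astrophysics the accepted screening correction is Salpeter's factor [3]. For capture it was studied numerically by Gruzinov and Bahcall [4] and derived in mean field theory by Brown and Sawyer [5]. Many-body perturbation theory and virial expansions also give contact densities [6,7], but without bounds on the omitted terms.

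Rigorous results, reviewed in [8], are more limited. Dilute quantum plasmas are known to approach ideal mixtures [9]. Debye–Hückel theory has been proved for classical systems [10], most recently for the two-dimensional one-component plasma [11]. The closest quantum theorems, of Fontaine and of Gorunovich [12], require charge symmetry and a combined classical and mean field limit. They do not cover electrons and protons at fixed $\hbar$.

Our purpose is to prove, for a nucleus of charge $Ze$ in the interacting system,

$$\bar n=n\,G(T)\,e^{-Zl_T/\Lambda_D}\left[1+O(n^{3/4-\delta})\right].\tag{3}$$

Here $l_T=e^2/k_BT$, $\Lambda_D$ is the Debye length, and $G$ is the Coulomb factor of Eq. (40). The form of Eq. (3) is the one predicted in [3–6]. What is new, to our knowledge, is its proof from the Hamiltonian, with an error bound uniform in the volume.

In Sec. II the potential and the particle correlations are bounded. In Sec. III the contact density is reduced to an average over a slowly varying potential. In Sec. IV that average is computed, which gives the main theorem. The zero energy bound of [1] is examined in Sec. V, and Sec. VI summarizes the results and their limits.

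## II. The Coulomb Plasma

There are finitely many species $\alpha$ of fermions, with masses $m_\alpha$, charges $q_\alpha\neq0$ and anticommuting fields $\psi_\alpha$. Each spin state counts as a species. We set $\hbar=e=k_BT=1$. In a periodic cube of side $L$, averages are taken with the grand canonical weight $e^{-K}$, where

$$K=\sum_i\Big(\frac{p_i^2}{2m_i}-\mu_i\Big)+\sum_{i<j}q_iq_jv(x_i-x_j),\qquad(-\nabla^2+L^{-2})v=4\pi\delta .\tag{4}$$

The term $L^{-2}$ regulates the zero mode. One has $v=1/|x|+O(1/L)$, with $|x|$ the periodic distance. The activities are

$$z_\alpha=(m_\alpha/2\pi)^{3/2}e^{\mu_\alpha}=c_\alpha z,\qquad\sum_\alpha q_\alpha c_\alpha=0,\qquad\kappa^2=4\pi\sum_\alpha q_\alpha^2z_\alpha ,\tag{5}$$

with the $c_\alpha>0$ fixed.

Fix $0<\epsilon<1/10$ and put $\ell=z^{-\epsilon}$, $\nu=z\ell^3$. Every estimate holds for $z$ small and $L\ge L_0(z)$, with constants $c,C>0$ independent of $z$ and $L$. We write $A\prec B$, or $A=O_\prec(B)$, if $|A|\le C\ell^{C'}B$ with an exponent $C'$ independent of $\epsilon$. *Negligible* means $O(z^p)$ for every $p$.

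Let $w$ be the periodic solution of $(-\nabla^2+\ell^{-2})w=4\pi\delta$, and let $\bar v=v-w$. This is the periodization of $\int_{1/L}^{1/\ell}e^{-t|x|}dt$, so

$$0\le\bar v\le\frac C{\ell+|x|},\qquad|\nabla\bar v|\le\frac C{(\ell+|x|)^2}.\tag{6}$$

With $\varrho$ the microscopic charge density, the potential is $\Phi=v*\varrho$ and its long range part is $\phi=\bar v*\varrho$.

### A. Local Stability

Let $\chi=\theta^2$ be the periodization of $\exp(-\frac1{10}\sqrt{1+x^2/\ell^2})$. Then $|\nabla\chi|\le0.1\chi/\ell$, $|\nabla^2\chi|\le0.3\chi/\ell^2$, and $\chi>1/2$ for $|x|\le\ell$. Let $d_i$ be the smaller of $1$ and the distance from $x_i$ to its nearest neighbor. With $\chi_i=\chi(x_i)$, define

$$\mathcal N=\sum\chi_i,\quad\mathcal D=\sum\chi_id_i^{-2},\quad\mathcal E=\sum\chi_iq_i\phi(x_i),\quad\mathcal F=\int\chi|\nabla\phi|^2 .$$

An argument $y$ will mean that $\chi$ is centered at $y$.

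The balls of radius $d_i/2$ are disjoint, so $\sum\chi_id_i^3\le C\ell^3$. Hölder's inequality gives

$$\mathcal D\ge c\,\ell^{-2}\mathcal N^{5/3},\qquad\text{and also}\quad\mathcal D\ge\mathcal N .\tag{7}$$

Lieb and Yau [13, Theorem 5] proved $\sum p_i^2\ge c\sum\delta_i^{-2}$ for fermions in $\mathbb R^3$. Here $\delta_i$ is the nearest neighbor distance, and $c$ depends only on the number of internal states.

To localize this, take a smooth $0\le\vartheta\le1$, equal to $1$ within distance $2$ of $y$ and zero beyond distance $3$. For each set $J$ of particles, multiply the wave function by $\prod_{i\in J}\vartheta_i\prod_{i\notin J}(1-\vartheta_i^2)^{1/2}$ and apply their inequality to the variables in $J$. Summing over $J$ gives $\sum_{|x_i-y|\le1}(d_i^{-2}-1)\le C\sum\vartheta_ip_i^2\vartheta_i$. Integration against $\chi(y)$ gives

$$\mathcal D\le C\Big(\sum\theta_ip_i^2\theta_i+\mathcal N\Big).\tag{8}$$

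For the short range interaction we use a weighted form of Onsager's argument [14]. Replace each particle by a spherical shell of radius $d_i/4$ with the same exterior $w$-potential. Call the resulting charge density $\hat\varrho$, and put $u=w*\hat\varrho$.

Let $\hat\chi$ be $\chi$ composed with the map that acts radially as $r\mapsto2(r-d_i/4)_+$ within distance $d_i/2$ of $x_i$ and is the identity elsewhere. Then $\hat\chi=\chi_i$ on shell $i$ and $|\nabla\hat\chi|\le0.2\hat\chi/\ell$. Hence

$$4\pi\int\hat\chi\hat\varrho u=\int\left[\hat\chi(|\nabla u|^2+\ell^{-2}u^2)+u\nabla\hat\chi\cdot\nabla u\right]\ge0 .$$

Removing the self energies leaves

$$\sum_{i\ne j}\chi_iq_iq_jw(x_i-x_j)\ge-C\sum\chi_i/d_i .\tag{9}$$

With $\chi=1$ and $w=v$, the same argument gives stability of matter. In particular, all moments of the particle number and energy are finite at fixed $L$.

For the long range interaction put

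$$\tilde\chi=(\ell^{-2}+L^{-2})\chi-\nabla^2\chi,\qquad U^2=\int\tilde\chi\phi^2\Big/\int\tilde\chi .$$

Note that $0.7\chi\le\ell^2\tilde\chi\le2.3\chi$. The field obeys $(-\nabla^2+\ell^{-2})(-\nabla^2+L^{-2})\phi=4\pi(\ell^{-2}-L^{-2})\varrho$. Integration by parts therefore yields

$$4\pi(\ell^{-2}-L^{-2})\mathcal E=\int\Big[\chi(\nabla^2\phi)^2+2\nabla\chi\cdot\nabla\phi\,\nabla^2\phi+\tilde\chi|\nabla\phi|^2+\frac{\chi\phi^2}{\ell^2L^2}-\frac12\phi^2\nabla^2\tilde\chi\Big].$$

The first three terms total at least $c\ell^{-2}\mathcal F$. The last is a positive multiple of $-\nabla_y^2U(y)^2$. For nondecreasing $H\ge0$, translation invariance gives $-\langle H(U^2)\nabla_y^2U^2\rangle=\langle H'(U^2)|\nabla_yU^2|^2\rangle\ge0$. Also $|\nabla^2\tilde\chi|\le C\ell^{-4}\chi$. Thus

$$\langle H(U^2)\,\mathcal E\rangle\ge c\langle H(U^2)\,\mathcal F\rangle,\qquad\mathcal E\ge-C_1\ell U^2 .\tag{10}$$

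### B. Removing a Particle

Let $E_n$ and $\pi_n$ be the eigenvalues and Gibbs weights in a joint eigenbasis of $K$ and the total momentum. Multiply $e^{t-\omega}\ge1+t-\omega$, with $\omega=E_m-E_n$, by $\pi_n|A_{mn}|^2$ and sum. This gives the energy–entropy inequality [15],

$$\langle A^\dagger[K,A]\rangle\ge(1+t)\langle A^\dagger A\rangle-e^t\langle AA^\dagger\rangle .\tag{11}$$

For real Lipschitz functions $F,W$ of the configuration we also have, in the sense of quadratic forms,

$$\mathrm{Re}\,\langle F[K,W]\rangle=\Big\langle\sum_j\nabla_jF\cdot\nabla_jW/2m_j\Big\rangle .\tag{12}$$

In Eq. (11) take $A=\psi_\alpha(f_{\mathbf k})W$, where $\psi_\alpha(f)$ annihilates the state $f$ and $f_{\mathbf k}=L^{-3/2}\theta e^{i\mathbf k\cdot x}$. Take $t=t_0+\mu_\alpha-\mathbf k^2/4m_\alpha$. Sum over $\alpha$ and $\mathbf k$, using $\frac12\{\chi,p^2\}=\theta p^2\theta-|\nabla\theta|^2$. The chemical potentials cancel on the left, and

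$$\Big\langle W\Big[\sum_i\frac{\theta_ip_i^2\theta_i-2|\nabla\theta_i|^2}{4m_i}+(1+t_0)\mathcal N+\sum_{i\ne j}\chi_iq_iq_jv(x_i-x_j)\Big]W\Big\rangle\le\sum_{\alpha,\mathbf k}e^t\langle AA^\dagger\rangle+\mathrm{Re}\langle W\mathcal N[K,W]\rangle .\tag{13}$$

Suppose $W=W(\xi)\ge0$ is nondecreasing, with $W$ and $W'$ of polynomial growth. Suppose $\xi$ is Lipschitz and changes by at most $b$ when a particle is added. Put $W^+=W(\xi+b+\epsilon b)$.

Cut the range of $\xi$ into slices of width $\epsilon b$. The part of $\psi^\dagger(f)\Psi$ in one slice depends only on the part of $\Psi$ within $b$ of that slice. Each value of $\xi$ is within $b$ of at most $2/\epsilon+2$ slices, and $\psi^\dagger(f)$ has operator norm $\|f\|$. Hence $\langle AA^\dagger\rangle\le C\|f_{\mathbf k}\|^2\langle(W^+)^2\rangle$. Moreover $\sum e^t\|f_{\mathbf k}\|^2\le Ce^{t_0}\nu$.

On the left of Eq. (13), the $\bar v$ part of the interaction is $\mathcal E-\bar v(0)\sum\chi_iq_i^2$. The $w$ part is controlled by Eqs. (8) and (9). Choosing $t_0$ large proves the following.

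**Lemma 1:** For each fixed $B$, with $|\nabla W|^2=\sum_j|\nabla_jW|^2$,

$$\langle W^2(c\mathcal D+B\mathcal N+\mathcal E)\rangle\le C_B\,\nu\langle(W^+)^2\rangle+C\Big\langle\mathcal N|\nabla W|^2+\frac W\ell\sum_j\chi_j|\nabla_jW|\Big\rangle .\tag{14}$$

### C. Bounds on the Potential

We now show that $\phi$ is bounded outside an event of negligible probability. For a constant $s_0\ge1$ to be chosen, put

$$R=\ell(U-s_0)_+,\qquad S=1+(\mathcal N-\ell)_+,\qquad\|F\|_p=\langle|F|^p\rangle^{1/p}.$$

In this subsection $C$ is independent of $s_0$ and of the exponents $k,p$, while $C_k$ and $C_p$ may depend on them.

*(i) Particle number.* Take $W^2=S^k$. Since $\mathcal N\le2\ell S$, the right side of Eq. (14) is at most $C_k\langle S^k\rangle$. By Eq. (10), $\mathcal E\ge-2C_1(s_0^2\ell+R^2/\ell)$. For $B=2C_1s_0^2+1$ one has $S^k(B\mathcal N-2C_1s_0^2\ell)\ge S^{k+1}-C_k\ell$. Therefore

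$$\langle S^k\mathcal D\rangle\le C_k\left(\ell+\ell^{-1}\langle S^kR^2\rangle\right).$$

With $p=k+5/3$, Eq. (7) and Young's inequality give $\langle S^p\rangle\le C_p(\ell^3+\ell^{3p/5}\langle R^{6p/5}\rangle)$. Thus

$$\|S\|_p\le C_p\,\ell^{3/5}(1+\|R\|_{6p/5})^{6/5}\qquad(p\ge5).\tag{15}$$

*(ii) Removal at large potential.* Since $U$ is a norm of $\phi$, Eq. (6) shows that adding a particle changes $\ell U$ by at most a constant $b$. It also gives $|\nabla_j\ell U|\le C\ell^{-1}(1+|x_j|/\ell)^{-2}$. Hence

$$|\nabla\ell U|^2\le C\ell^{-2}\mathcal N',\qquad\mathcal N'=\sum_j(1+|x_j|/\ell)^{-4}.$$

The variable $\mathcal N'$ is at most a constant times an average of translates of $\mathcal N$. So

$$\|\mathcal N'\|_p\le C\|\mathcal N\|_p\le C_p\,\ell\,(1+\|R\|_{6p/5})^{6/5}.\tag{16}$$

Take $k\ge2/\epsilon$, $B=1$ and $W^2=R_1^k$, where $R_1=(\ell(U-s_0)+b)_+$. The gradient terms in Eq. (14) are at most

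$$C_k\ell^{-2}\mathcal N(\mathcal N'R_1^{k-2}+R_1^{k-1})\le\tfrac12\mathcal NR_1^k+C_k\ell^{-k}\mathcal N(1+\mathcal N')^{k/2}.$$

By Eq. (16) the last term has mean at most $C_k\ell^{1-k/2}(1+\langle R^k\rangle)$, and $\ell^{1-k/2}\le\nu/\ell$. Also $(W^+)^2\le2R^k+C_k$. The first inequality of Eq. (10) now gives

$$\langle R_1^k(\mathcal N+\mathcal F)\rangle\le\nu\left(C\langle R^k\rangle+C_k\right).\tag{17}$$

*(iii) Insertion at large potential.* Let $f$ be a real, smooth, normalized bump of scale $\ell$, supported in $|x|\le\ell$. Put $\bar\phi=\int f^2\phi$ and

$$W_\pm=(1-2\mathcal N)_+\left[\ell\left(\min(U,\pm2\bar\phi)-s_0\right)_+\right]^{k/2}.$$

In Eq. (11) take $A=\psi_\alpha^\dagger(fe^{i\mathbf k\cdot x})W_\pm$ and $t=-\mu_\alpha$, with $\pm q_\alpha<0$ and $|\mathbf k|\le1$.

The weight vanishes unless the support of $f$ is empty, so there are no exchange terms. The new particle has bounded kinetic energy, and potential energy $q_\alpha\bar\phi+O(1/\ell)\le-cs_0+C$. By Plancherel's theorem, the average of $e^t\langle AA^\dagger\rangle$ over $\mathbf k$ is at most $C\nu^{-1}\langle\mathcal NR_1^k\rangle$. Together with Eq. (12) this gives

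$$(cs_0-C)\langle W_\pm^2\rangle\le C\nu^{-1}\langle\mathcal NR_1^k\rangle+C\langle|\nabla W_\pm|^2\rangle .\tag{18}$$

The gradient bound for $U$ also holds for $\bar\phi$. By Eq. (16) the last term is thus at most $C_k\ell^{-2}\langle R^k+\mathcal N'R^{k-2}\rangle\le C_k\ell^{-1}(1+\langle R^k\rangle)$.

Log-concave probability densities satisfy a Poincaré inequality [16]. Applied to $\chi$ before periodization, it gives $U\le|\bar\phi|+C(\mathcal F/\ell)^{1/2}$. Wherever $R>0$, therefore, either $|\bar\phi|\ge U/2$ or $\mathcal F\ge c$. Separating the cases $\mathcal N\le1/4$ and $\mathcal N>1/4$,

$$R^k\le4(W_+^2+W_-^2)+CR^k(\mathcal N+\mathcal F).$$

Eqs. (17) and (18) then yield

$$\langle R^k\rangle\le\Big(\frac C{cs_0-C}+C\nu\Big)\langle R^k\rangle+C_k .$$

Choose $s_0$ so that the coefficient is below $1/2$. With Eq. (15) we obtain, for every $p$,

$$\|R\|_p\le C_p,\qquad\|S\|_p\le C_p\ell^{3/5}.\tag{19}$$

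*(iv) Consequences.* With $\eta=(\ell^{-2}-L^{-2})w/4\pi$ one has $\phi=\eta*\phi+\eta*w*\varrho$. Apply the Schwarz inequality to the first term and $\eta*w\le C\chi/\ell$ to the second. Then

$$\sup_{|x|\le\ell}|\phi(x)|\le C(U+\mathcal N/\ell)\le C\left[s_0+1+(R+S)/\ell\right].$$

Next take $W^2=S(y)^k$ in Eq. (14), for any $y$. Eqs. (10) and (19) give

$$\langle S(y)^k\mathcal D\rangle\le C_k\left\langle S(y)^k\left[1+\ell U^2+\ell^{-2}\mathcal N(1+\mathcal N(y))\right]\right\rangle\le C_k\ell^{1+3k/5}.$$

Since the exponents are arbitrary, Markov's inequality proves the following.

**Lemma 2:** There is a constant $C_*$ for which $(\sup_{|x|\le\ell}|\phi(x)|-C_*+2)_+$ has negligible moments. For each $p$, the mean of $\mathcal N(y)^p\,\mathcal D\,1_{\{\mathcal N(y)>2\ell\}}$ is negligible, uniformly in $y$.

### D. Particle Clusters

Take $k\le4$ unit cubes $B_1,\dots,B_k$ at arbitrary positions, and set

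$$\xi=\sum_i\big(1-\ell^{-1}\mathrm{dist}(x_i,\textstyle\bigcup B_j)\big)_+^2,\qquad W^2=e^{t\min(\xi,k)},\qquad e^{(1+\epsilon)t}=\frac1{\nu\ell}.$$

Sum Eq. (14) over the centers of the cubes, and let $\mathcal N$ and $\mathcal D$ denote the sums. By Lemma 2, $B\mathcal N$ absorbs $\mathcal E$ up to a negligible error.

Since $|\nabla\xi|^2\le4\xi/\ell^2$, the gradient terms are at most $Ct^2\ell^{-2}\mathcal NW^2$ and are absorbed too. Here $b=1$, so $\nu(W^+)^2\le W^2/\ell$. Finally $W^2\le1+C\mathcal NW^2$, because $\xi>0$ forces $\mathcal N\ge c$. Hence $\langle W^2\mathcal D\rangle\le1$, and

$$\langle\mathcal D\,1_{\{\xi\ge k\}}\rangle\le e^{-kt}\le z^{k(1-5\epsilon)} .$$

By Lemma 2 we may assume that the cubes contain at most $C\ell$ particles. This proves a bound of the type known from Ruelle's work on short range forces [17].

**Lemma 3:** The $k$-particle densities, $k\le4$, satisfy uniformly in the cubes

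$$\int_{B_1\times\dots\times B_k}\rho_k\Big(1+\sum_{i<j}|x_i-x_j|^{-2}\Big)\prec z^k .\tag{20}$$

## III. Electron Correlations

Let $\Theta=(e^{-K}/\mathrm{Tr}\,e^{-K})^{1/2}$. We use the inner product $(A,B)=\mathrm{Tr}A^\dagger B$ and its norm $\|\cdot\|$.

One particle ($k=1$) and a pair of different species ($k=2$) are treated together. Their total charge, mass and chemical potential are $Q$, $M$ and $\mu$. For the pair, $\mathbf x=(X,r)$ denotes center of mass and relative coordinates, $m_r$ is the reduced mass, and

$$\psi(\mathbf x)=\psi_\beta(x_2)\psi_\alpha(x_1),\qquad\Phi(\mathbf x)=q_\alpha\Phi(x_1)+q_\beta\Phi(x_2).$$

For $k=1$ the second particle and all dependence on $r$ are omitted.

We seek $\|\psi(\mathbf 0)\Theta\|^2$. This is the density $n_\alpha$ for $k=1$, and $n_\alpha n_\beta g_{\alpha\beta}(0)$ for $k=2$, with $g_{\alpha\beta}$ the pair distribution function. The eigenfunctions have definite total momentum, and their $H^2$ norms grow polynomially with energy and particle number. So at fixed $L$ the map $r\mapsto\psi(0,r)\Theta$ is bounded and continuous.

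### A. The Slow Potential

Let $\varphi(x)$ be $\phi(x)$ clipped to $[-C_*,C_*]$. Put $\varphi=\varphi(0)$ and $\sigma^2=\langle\varphi^2\rangle$. We show that near the origin $\Phi$ is close to $\varphi$, and that $\varphi$ is almost conserved.

Let $\zeta$ be a smooth radial bump of scale $z^{-1/2}$, normalized so that $\zeta*v=v$ outside its support. Then $v_1=\bar v-\zeta*\bar v$ obeys $|\nabla v_1(y)|\le C(1+|y|)^{-2}e^{-c\sqrt z|y|}$. Write

$$\Phi(x)-\phi(0)=\left[\zeta*\phi(x)-\zeta*\phi(0)\right]+\sum_jq_j\omega(x_j),\qquad\omega(y)=w(x-y)+v_1(x-y)-v_1(y).$$

By Lemma 2 the bracket is at most $Cz^{1/2}|x|$, up to a term with negligible moments. On each unit cube $B$ we have $|\omega(y)|\le\omega_B(1+|x-y|^{-1})$, where

$$\sum_B\omega_B^2\prec(1+|x|)^2,\qquad\sum_B\omega_B\prec z^{-1/2}(1+|x|).$$

By translation invariance we may average the origin over a unit cube. Lemma 3 then bounds the mean square of the sum over $j$ by

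$$O_\prec\Big(z\sum\omega_B^2+z^2\big(\sum\omega_B\big)^2\Big)=O_\prec\big(z(1+|x|)^2\big).$$

Each further particle required to lie in a given cube supplies a factor $z$. When $x$ is the position of such a particle, the singular factor in Eq. (20) controls $|x-x_j|^{-2}$. With $N_1=\sum_je^{-2|x_j|}$ and $\mathcal M^2=N_1+N_1^2$, this gives

$$\langle\mathcal M^2\rangle\prec z,\qquad\langle(\Phi(x)-\varphi)^2(1+\mathcal M^2)\rangle\prec z(1+|x|)^2,\tag{21}$$

$$\int e^{-|r|}\,\|(\Phi(\mathbf x)-Q\varphi)\psi(\mathbf x)\Theta\|^2\,dr\prec z^{k+1}\qquad(X=0).\tag{22}$$

Now let $\mathcal LA=[A,K]$ and $\mathcal PA=[A,P]$, with $P$ the total momentum. Let $g$ be a real function of $\varphi$ with $|g|,|g'|\le1$. Symmetrizing Eq. (12) gives, with $\omega=E_m-E_n$,

$$\sum_{m,n}\pi_n|g_{mn}|^2\,\omega(1-e^{-\omega})=\Big\langle\sum_j|\nabla_jg|^2/m_j\Big\rangle\prec z .$$

Here we used $\int|\nabla\bar v|^2\le C$ and Lemma 3. The factor $\omega(1-e^{-\omega})$ dominates both $c\min(\omega^2,1)$ and $(1-e^{-\omega/2})^2$.

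Eq. (21) also gives $\langle(\varphi(y)-\varphi)^2\rangle\prec z(1+|y|)^2$. A Gaussian average over $y$ bounds $(g\Theta,(1-e^{-\mathcal P^2})g\Theta)$. Altogether,

$$\|[g,\Theta]\|^2+\big(g\Theta,\min(1,\mathcal L^2+\mathcal P^2)\,g\Theta\big)\prec z .\tag{23}$$

Put $\tilde g=e^{-\mathcal L^2-\mathcal P^2}g$. This is a Gaussian average of space and time translates of $g$, so $\tilde g$, $\mathcal L\tilde g$, $\mathcal P\tilde g$ and $\mathcal P^2\tilde g$ have bounded operator norms. Eq. (23) implies

$$\|(\tilde g-g)\Theta\|+\|(\mathcal L\tilde g)\Theta\|+\|(\mathcal P\tilde g)\Theta\|+\|(\mathcal P^2\tilde g)\Theta\|\prec z^{1/2},\qquad\|\tilde g\Theta\|^2-\langle g^2\rangle\prec z .\tag{24}$$

Exchange terms are controlled as follows. For an operator valued $Z(\mathbf x)$ write $Z\cdot\psi=\int Z(\mathbf x)\psi(\mathbf x)d\mathbf x$. Then

$$\Big|(Z\cdot\psi,Z'\cdot\psi)-\int(Z,Z')\,d\mathbf x\Big|\le C[Z][Z'],\qquad[Z]^2=\int e^{2\sum|x_i|}\|Z(\mathbf x)\mathcal M\|^2d\mathbf x .\tag{25}$$

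To see this, normal order $\psi(\mathbf x')\psi^\dagger(\mathbf x)$. The fully contracted term is $\int(Z,Z')$. In each other term apply the Schwarz inequality, with weights $e^{\pm(|x_i|-|x_i'|)}$ for the uncontracted particles.

### B. Thermal Propagation

Put $\mathcal A=\mathcal L+\mu-\mathcal P^2/2M$, which removes the center of mass motion. Let $u_s=e^{-sh}\delta$, where $h=p^2/2m_r+q_\alpha q_\beta v(r)$ acts on $\mathbb R^3$. Since $v$ is in the Kato class uniformly in $L$, the Gaussian heat kernel bound [18] holds:

$$0\le u_s(r)\le Cs^{-3/2}e^{Cs-cr^2/s}.$$

Let $\gamma(X)$ have Fourier transform $e^{-P^2/4M}$, and let $f_s$ be the periodization of $\gamma(X)u_s(r)$. The $L^2$ norms of $u_s$, $f_s$ and $\nabla_Xf_s$, with the exponential weights needed in Eqs. (22) and (25), are at most $Ce(s)$, where

$$e(s)=(1+s^{-3/4})e^{c_0s}.$$

We take the constant $c_0$ large enough to absorb also the growth in $s$ of $e^{-sQ\varphi}$ and of its derivative in $\varphi$.

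For $B_s(X)=\int u_s(r)\psi(X,r)dr$, the field equation reads

$$(\partial_s+\mathcal A)B_s(X)=\int u_s(r)\Phi(\mathbf x)\psi(\mathbf x)\,dr .\tag{26}$$

Comparing matrix elements gives $B\Theta=e^{-\mathcal L/2}(\Theta B)$ for any $B$. Hence

$$Y_t:=e^{-\mu/2}B_t(0)\Theta=e^{-\mathcal A/2}\left[\Theta\,(f_t\cdot\psi)\right]\qquad(t>0).\tag{27}$$

The operator $\mathcal A$ is not bounded below, so Eq. (27) cannot be expanded directly. Let $\Pi_-$ project onto $\mathcal A<-\Omega$, with $\Omega=c_0+1+2|Q|C_*$, and let $\Pi_+=1-\Pi_-$. For any path $I_s$ of growth $O(e^{c_0s})$, with defect $\Delta_s=(\partial_s+\mathcal A)I_s$, integration of each matrix element gives

$$\Pi_-I_\tau=-\int_0^\infty e^{s\mathcal A}\Pi_-\Delta_{\tau+s}\,ds,\tag{28}$$

$$e^{-\tau\mathcal A}\Pi_+I_0=\Pi_+I_\tau-\int_0^\tau e^{-(\tau-s)\mathcal A}\Pi_+\Delta_s\,ds .\tag{29}$$

For a fixed Lipschitz function $g_0$ choose

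$$g_s=g_0(\varphi)e^{-sQ\varphi},\qquad I_s=\tilde g_s\Theta\,(f_{t+s}\cdot\psi).$$

By Eq. (26), $\Delta_s=(f_{t+s}Z_s+\nabla_Xf_{t+s}\cdot Z_s')\cdot\psi$, where

$$Z_s=\tilde g_s\Theta\Phi(\mathbf x)-Q\,\widetilde{\varphi g_s}\,\Theta+\Big[\Big(\mathcal L-\frac{\mathcal P^2}{2M}\Big)\tilde g_s\Big]\Theta,\qquad Z_s'=-\frac iM(\mathcal P\tilde g_s)\Theta .\tag{30}$$

The first two terms of $Z_s$ cancel to order $z^{1/2}$. Indeed Eqs. (21), (23) and (24) let us replace each by $Q\varphi g_s\Theta$. The other terms are of order $z^{1/2}$ by Eq. (24). After multiplication on the right by $\mathcal M$, every term is separately of that order by Eq. (21). Thus Eq. (25) gives

$$\|\Delta_s\|\prec z^{1/2}e(t+s).\tag{31}$$

Put $V_t=e^{-Q\varphi/2}\Theta\,(f_{t+1/2}\cdot\psi)$. First use Eqs. (27)–(29) with $g_0=1$. Then use Eq. (28) with $g_0=\varphi e^{-Q\varphi/2}$ and $t$ replaced by $t+1/2$. Removing the tildes by Eqs. (24) and (25), we find

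$$\|\Pi_+Y_t-V_t\|+\|\Pi_-(\varphi V_t)\|\prec z^{1/2}e^{c_0t}.\tag{32}$$

It remains to bound $y(t)=\|\Pi_-Y_t\|$. Eqs. (22) and (26) and the Schwarz inequality in $r$ give

$$\|(\partial_t+\mathcal A)Y_t-Q\varphi Y_t\|\prec z^{1/2}e(t).$$

By Eq. (32), $\|\Pi_-(\varphi Y_t)\|\le C_*y(t)+O_\prec(z^{1/2}e^{c_0t})$. Now apply Eq. (28) to the path $Y_t$. The number $y^*=\sup_te^{-c_0t}y(t)$ is finite at fixed $L$ and satisfies

$$y^*\le\frac{|Q|C_*}{\Omega-c_0}\,y^*+O_\prec(z^{1/2}).$$

The coefficient is below $1/2$. Hence, uniformly for $0<t\le1$,

$$\|\Pi_-Y_t\|+\|Y_t-V_t\|\prec z^{1/2}.\tag{33}$$

### C. The Contact Density

The error in Eq. (33) is as large as the Debye correction. The norm of $Y_t$, however, can be found more accurately.

Take $g_0=1$ and square Eq. (29) at $\tau=1/2$. In the cross term, Eqs. (28) and (29) give $e^{-(1/2-s)\mathcal A}\Pi_+I_{1/2}=I_{1-s}+O_\prec(z^{1/2})$. Therefore

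$$\|Y_t\|^2=\|I_{1/2}\|^2-2\,\mathrm{Re}\int_0^{1/2}(I_{1-s},\Delta_s)\,ds+O_\prec(z).\tag{34}$$

By Eqs. (24) and (25), $\|I_{1/2}\|^2=\|f_{t+1/2}\|^2\langle e^{-Q\varphi}\rangle+O_\prec(z)$.

In the integral use Eq. (25) and $\|(\tilde g_{1-s}-1)\Theta\|\le C\sigma$. Up to $O_\prec(z^{1/2}\sigma+z)$, only $(\Theta,Z_s)$ and $(\Theta,Z_s')$ remain. The terms beginning with $\mathcal L$ or $\mathcal P$ drop out, because $\mathcal L\Theta=\mathcal P\Theta=0$. With $F=g_s-1$, what is left is

$$(\Theta,Z_s)=\langle\Phi(\mathbf x)-Q\varphi\rangle+(\tilde F\Theta,\Theta\Phi(\mathbf x))-(F\Theta,Q\varphi\Theta).$$

The first term is negligible, since translation invariance gives $\langle\phi\rangle=(1-\ell^2/L^2)\langle\Phi\rangle$. Both entries of the last inner product have norm $O(\sigma)$. They differ from the entries of the preceding one by $O_\prec(z^{1/2}(1+|\mathbf x|))$. The integral in Eq. (34) is thus $O_\prec(z^{1/2}\sigma+z)$.

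Let $t\to0$. As $L\to\infty$, the Feynman–Kac formula and the Gaussian bound show that $e^\mu\|f_{1/2}\|^2$ tends to $z_\alpha$ for $k=1$, and to $z_\alpha z_\beta G_{\alpha\beta}$ for $k=2$. Here

$$G_{\alpha\beta}=(2\pi/m_r)^{3/2}\,\langle0|\exp\!\left[-p^2/2m_r-q_\alpha q_\beta/|r|\right]|0\rangle .$$

Finally, for any bounded real function $F$ of the configuration, Eqs. (33) and (25) evaluate $(Y_t,FY_t)$. We have obtained a quantum form of B. Widom's insertion formula [19].

**Lemma 4:** With errors $O_\prec(z^{1/2}\sigma+z)$,

$$\frac{n_\alpha}{z_\alpha}=\langle e^{-q_\alpha\varphi}\rangle,\qquad\frac{n_\alpha n_\beta\,g_{\alpha\beta}(0)}{z_\alpha z_\beta\,G_{\alpha\beta}}=\langle e^{-(q_\alpha+q_\beta)\varphi}\rangle .\tag{35}$$

Moreover,

$$z_\alpha^{-1}\langle\psi_\alpha^\dagger(x)F\psi_\alpha(x)\rangle=\langle Fe^{-q_\alpha\varphi(x)}\rangle+O_\prec\big(z^{1/2}\langle F^2\rangle^{1/2}+z\sup|F|\big).\tag{36}$$

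## IV. Debye Screening

The moments of $\varphi$ now follow from Poisson's equation. Let $\lambda$ be a fixed multiple of $\kappa$, and let $\mathcal G\ge0$ be the kernel of $\lambda^2(-\nabla^2+L^{-2}+\lambda^2)^{-1}$. Then

$$\Phi=\mathcal G*(\Phi+4\pi\varrho/\lambda^2),\qquad\int\mathcal G\le1 .$$

As $L\to\infty$, direct integration gives $\int\mathcal G\bar v\to\lambda/(1+\lambda\ell)=\lambda+O_\prec(z)$. Eq. (6) gives $\int\mathcal G\bar v^2\prec z$.

Multiply the identity for $\Phi(0)$ by $\varphi^p$, with $p=1$ or $3$, and average. Use Eq. (21) for the terms with $\Phi$ and Eq. (36) for the term with $\varrho$. Adding a particle at $x$ shifts $\varphi$ by $q_\alpha\bar v(x)$, outside an event of negligible probability. The result is

$$\langle\varphi^{p+1}\rangle=\int\mathcal G(x)\Big\langle\varphi(x)\varphi^p+\frac{4\pi}{\lambda^2}\sum_\alpha q_\alpha z_\alpha e^{-q_\alpha\varphi(x)}\big(\varphi+q_\alpha\bar v(x)\big)^p\Big\rangle dx+O_\prec\big(z^{1/2}\langle\varphi^{2p}\rangle^{1/2}+z\big).\tag{37}$$

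Put $J(t)=-4\pi\kappa^{-2}\sum q_\alpha z_\alpha e^{-q_\alpha t}$. By Eq. (5), $J(0)=0$, $J'(0)=1$, and $c\le J'\le C$ on $[-C_*,C_*]$.

First take $p=3$. Choose $\lambda/\kappa$ so large that $|t-\kappa^2J(t)/\lambda^2|\le(1-c)|t|$ on that interval. Hölder's inequality and $\varphi^6\le C_*^2\varphi^4$ give

$$\langle\varphi^4\rangle\le(1-c)\langle\varphi^4\rangle+O_\prec\big(z^{1/2}\langle\varphi^4\rangle^{1/2}+z\big).$$

Hence $\langle\varphi^4\rangle\prec z$. It follows that $\sigma\prec z^{1/4}$ and $\langle|\varphi|^3\rangle\prec z^{3/4}$.

Next take $p=1$ and $\lambda=\kappa$. Since $t-J(t)=O(t^2)$ and $J'(t)=1+O(t)$,

$$\sigma^2=\int\mathcal G(x)\big\langle[\varphi(x)-J(\varphi(x))]\varphi+\bar v(x)J'(\varphi(x))\big\rangle dx+O_\prec(z^{3/4})=\kappa+O_\prec(z^{3/4}).$$

The mean charge density is $\langle\Phi\rangle/4\pi L^2$, which vanishes as $L\to\infty$. Eq. (35) then gives $\langle J(\varphi)\rangle\prec z^{3/4}$, so $\langle\varphi\rangle\prec z^{1/2}$. Consequently

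$$\ln\langle e^{-Q\varphi}\rangle=-Q\langle\varphi\rangle+\tfrac12Q^2\kappa+O_\prec(z^{3/4}).$$

Insert this into Eq. (35). The mean potential cancels in $g_{\alpha\beta}(0)$, and by Eq. (5) it also cancels in $\sum n_\alpha$. Since $\epsilon$ is arbitrary, we arrive at the main result, stated in ordinary units.

**Theorem:** Fix the temperature, the masses, the charges and the ratios $c_\alpha$ in Eqs. (4) and (5). For every $\delta>0$ there are $C,z_0>0$ such that, for $z<z_0$, $L\ge L_0(z)$ and $\alpha\ne\beta$,

$$\left|g_{\alpha\beta}(0)-G_{\alpha\beta}\exp\Big(\frac{q_\alpha q_\beta\kappa}{k_BT}\Big)\right|\le Cz^{3/4-\delta}.\tag{38}$$

In addition $|n_\alpha/z_\alpha-1|\le Cz^{1/2-\delta}$, and the Debye–Hückel limiting law holds in the form

$$\Big|\sum_\alpha n_\alpha-\sum_\alpha z_\alpha-\frac{\kappa^3}{8\pi}\Big|\le Cz^{7/4-\delta}.\tag{39}$$

### A. Application to Electron Capture

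Let $\alpha$ be a nucleus of charge $Ze$. Then $\bar n=\sum_\beta n_\beta g_{\alpha\beta}(0)$, summed over the two electron spin states. The Debye length of all the charges, $\Lambda_D^{-2}=4\pi\sum q_\alpha^2n_\alpha/k_BT$, obeys $\kappa\Lambda_D=1+O(z^{1/2-\delta})$. Thus Eq. (38) proves Eq. (3).

The hydrogenic eigenfunctions give

$$G(T)=\Big\langle\frac{2\pi Ze^2/\hbar v}{1-e^{-2\pi Ze^2/\hbar v}}\Big\rangle_T+\frac{\lambda_T^3}{\pi a^3}\sum_{j=1}^\infty\frac1{j^3}\exp\Big(\frac{Zl_T}{2aj^2}\Big).\tag{40}$$

Here $a=\hbar^2/m_rZe^2$ and $\lambda_T=(2\pi\hbar^2/m_rk_BT)^{1/2}$, and the average is Maxwellian in the relative speed $v$.

Eq. (2) is the low velocity form of the first term. It omits the bound states, whose share of $\bar n$ does not vanish as $n\to0$, and it omits the screening factor. Screening lowers the capture rate. For two nuclei, Eq. (38) gives the corresponding Salpeter enhancement of the contact probability.

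## V. s-State Wavefunctions

The bound $\bar n\ge ne^{4\Lambda/a}$ of [1] concerns the zero energy wave function in a Yukawa potential. With $g=2\Lambda/a$,

$$u''(x)=-g\,\frac{e^{-x}}x\,u(x),\qquad u(0)=0,\quad u'(0)=1,\qquad\frac{\bar n}n=\frac1{u'(\infty)^2}.$$

By the Jost–Pais formula [20], $u'(\infty)=D(g):=\det(1-g\mathcal K)$. The operator $\mathcal K$ has kernel $\min(x,y)\,e^{-(x+y)/2}/\sqrt{xy}$, and it is positive with trace $1$.

Before the first bound state appears, $0<D(g)\le e^{-g}$, which is the bound of [1]. Beyond that point the variable scattering length has poles, so the positivity used in [1] is lost.

In fact no exponential lower bound can hold for all large $g$. Since $\mathcal K$ has finite trace, $D$ is entire with $|D(g)|\le e^{o(|g|)}$. Suppose $|D(g)|\le e^{-cg}$ for all large positive $g$. Then $D(g)D(-g)$ has exponential type zero and tends to zero along the real axis. By the Phragmén–Lindelöf theorem it vanishes identically, contradicting $D(0)=1$. Hence

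$$\liminf_{\Lambda/a\to\infty}\ \frac a\Lambda\,\ln\frac{\bar n}n\le0 .\tag{41}$$

## VI. Conclusion

The electron density at a nucleus in a dilute quantum plasma has been determined through the Debye correction, with a smaller remainder that is uniform in the volume. Screening was derived from the Coulomb Hamiltonian, with Fermi statistics and bound states retained throughout.

The theorem concerns equilibrium with the periodic interaction of Eq. (4). It requires fermionic nuclei, such as protons, $^3$He or $^7$Be. Bosonic nuclei and degenerate electrons are not covered. The constants depend on temperature and have not been evaluated, and we do not expect the exponent $3/4$ to be optimal.

The theorem does not apply to the chemical cell parameters of [1]. There $n\lambda_T^3\approx10^{-10}$ and $l_T/2a\approx630$, so the Saha ratio $n\lambda_T^3e^{l_T/2a}$ is far above the fully ionized equilibrium regime.
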